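# Stokes structure of difference modules in several variables and the Mellin transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a Stokes structure to every rational system of linear difference equations in $n$ variables, with no assumption at infinity, and prove that the resulting Riemann–Hilbert functor is fully faithful. We compute this functor on Mellin transforms of holonomic $\mathcal D$-modules by a minimax formula on rapid decay homology. The formula identifies the essential image. In one variable, it determines Shamoto's wild Stokes filtration of any Mellin transform.

## 1. Introduction

Shamoto [Sh1, Sh2] classified germs at infinity of difference modules in one variable by Stokes-filtered modules over a sheaf of periodic functions. He left open how this classification interacts with the algebraic Mellin transform. We answer that question in any number of variables. For $n>1$, this requires constructing the Riemann–Hilbert functor itself.

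The two sides of the correspondence are introduced in §1.1 and §1.2. The results are stated in §1.3.

### 1.1. Difference modules

Put $K=\mathbb C(s_1,\dots,s_n)$. A *difference module* is a finite-dimensional $K$-vector space with commuting bijections $\psi_1,\dots,\psi_n$, where $\psi_j$ is semilinear for the shift $s\mapsto s+\mathbf 1_j$. These modules form a category $\mathsf{Diffc}_n$.

Let $U$ be a smooth affine variety of dimension $d$, let $f\colon U\to\mathbb T=(\mathbb C^*)^n$ be a morphism, and let $(E,\nabla)$ be an algebraic flat bundle on $U$, possibly irregular. Set $\nabla_s=\nabla+\sum s_j\,d\log f_j$ and
$$\mathcal M(U,f,E)=H^d\big(\Omega^\bullet(U,E)\otimes K,\nabla_s\big),\qquad \psi_j\omega(s)=f_j\,\omega(s+\mathbf 1_j).$$
This module encodes the contiguity relations of the integrals $\int\omega f^s$. Every difference module has this form (Proposition 3.1).

### 1.2. Stokes structures

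Put $u_j=e^{2\pi is_j}$, $R=\mathbb C[u_1^{\pm1},\dots,u_n^{\pm1}]$ and $F=\mathbb C(u_1,\dots,u_n)$. A Stokes structure is a finite-dimensional $F$-vector space with two further data:

- lattices, which record the periodic poles of solutions;
- non-archimedean norms $\|\cdot\|_s$, which record growth and are diagonal on each piece of a finite partition of $\mathbb C^n$.

These structures form a category $\mathsf{St}_n$. To a local system with a good Stokes structure at the boundary of $U$, we attach its *topological Mellin transform*. This is its rapid decay homology with coefficients in $Ff^s$, with lattices and norms defined by a minimax over cycles.

### 1.3. The Riemann–Hilbert functor

Let $\mathrm{RH}(\mathcal M)$ be the space of solutions of $\mathcal M$ in a ring $\mathcal Q$ of meromorphic functions, together with their poles and growth.

**Theorem 1.1** (Theorem 3.5). *Integration identifies $\mathrm{RH}(\mathcal M(U,f,E))$ with the topological Mellin transform of the flat sections of $E^\vee$. In particular, for a basis $(\omega_i)$ and any rapid decay cycle $\gamma$,*
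$$\max_i\Big|\int_\gamma\omega_i\Big|\ \asymp\ \inf_{\gamma'\sim\gamma}\|\gamma'\|\qquad\text{on }\mathbb C^n .$$

Here $\|\gamma'\|$ is the largest size along $\gamma'$ of $f^s$ times the exponential factor of the coefficient (§2.3). The symbol $\asymp$ allows polynomial factors and a fixed trigonometric factor (§2.1). Thus the best bound obtainable by deforming the contour is always sharp. No nondegeneracy of critical points is assumed.

**Theorem 1.2** (Theorem 3.6). *The functor $\mathrm{RH}\colon\mathsf{Diffc}_n^{\rm op}\to\mathsf{St}_n$ is fully faithful. It is an equivalence onto the full subcategory of topological Mellin transforms.*

Aomoto [Ao] related difference systems in several variables to Euler integrals and steepest descent. Loeser and Sabbah [LS] developed the algebraic Mellin transform. Its sheaf-theoretic counterpart, without growth data in $s$, was studied by Gabber–Loeser [GL] and Fabbro [Fa]; see also [BV]. For closed one-forms on curves, a comparison of Stokes structures is proved in [Sh3]. The Fourier analogue of Theorem 1.1 is due to Malgrange [Ma] and Mochizuki [Mo2] in one variable, and to Kashiwara–Schapira [KS] in general. Their kernel is holonomic in all variables, whereas $f^s$ is not.

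Minimax heights of cycles are familiar from analytic combinatorics [DHP], and their duality from Novikov theory [Us]. Our lower bound is modelled on the twisted period relations [CM]. The main work is to make these ideas uniform in $s$, which we do with o-minimal geometry.

We treat rational coefficients, so the theorem of [Sh2] on convergent germs is not a special case. Our description of the essential image is topological but not local. We do not obtain local axioms for it.

### 1.4. Outline of the paper

Section 2 defines Stokes structures and the topological Mellin transform. Section 3 deduces the main theorems from one technical estimate, Theorem 3.4, which is proved in Section 4.

### 1.5. Notation

We put $\langle s\rangle=2+|s|$. An *absolute value* on $F$ is always non-archimedean and trivial on $\mathbb C^*$. *Definable* means definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. All chains are definable. They satisfy Stokes' formula, since they admit $C^1$ triangulations [CP]. The letter $C$ denotes a large constant which may change from line to line.

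## 2. Stokes structures

### 2.1. Preliminaries

For $P=\sum P_mu^m\in R$, put
$$|P|_s=\max\{|u(s)^m|:P_m\ne0\}.$$
This extends to an absolute value on $F$.

A *periodic hypersurface* $H$ is an irreducible component of $\{s:P(u(s))=0\}$ for some nonzero $P\in R$. It lies over a prime divisor of $\operatorname{Spec}R$, whose local ring we denote by $R_H$. For $0<\delta<1$, put $|P|_{H,\delta}=\delta^{\operatorname{ord}_HP}$. *Almost all* $H$ means all $H$ not contained in some fixed algebraic hypersurface.

For nonnegative functions of $s$, write $A\lesssim B$ if there are $C$ and nonzero $q\in\mathbb C[s]$, $Q\in R$ such that
$$|q(s)|\,|Q(u(s))|\,A(s)\le C\langle s\rangle^C|Q|_s\,B(s)\qquad\text{whenever }q(s)Q(u(s))\neq0 .$$
This relation is transitive and multiplicative. Write $A\asymp B$ if $A\lesssim B\lesssim A$. For $p\in K^\times$ and $P\in F^\times$, we have $|p(s)|\asymp1$ and $|P(u(s))|\asymp|P|_s$.

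**Lemma 2.1.** *Fix nonzero $q\in\mathbb C[s]$ and $Q\in R$. There is $C$ such that, for every $s$ and every $g$ holomorphic on the closed unit ball about $s$,*
$$|Q|_s|g(s)|\le C\sup_{|s'-s|\le1}|q(s')Q(u(s'))g(s')| .$$
*In particular, if $pg$ is entire for a nonzero polynomial $p$ and $|g|\lesssim1$, then $g\in K$.*

*Proof.* The functions $y\mapsto q(s+y)Q(u(s+y))/|Q|_s$ lie in a fixed finite-dimensional space and stay away from its origin. Each nonzero element of this space has no zero on some circle of radius at most $1$, centred at $0$ in a complex line. By compactness of the unit sphere of the space, the circles can be chosen so that our functions are uniformly bounded below on them. The maximum principle gives the inequality. Applied to $pg$, it shows that $pg$ has polynomial growth. ∎

**Lemma 2.2.** *Let $(b_i)_{i\in I}$ be a finite spanning family of an $F$-vector space, let $\lambda_i>0$, and let $|\cdot|_*$ be an absolute value. There is a basis $(b_i)_{i\in I'}$ such that the expansions $b_k=\sum_{i\in I'}P_{ik}b_i$ satisfy $|P_{ik}|_*\lambda_k\le\lambda_i$.*

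*Proof.* Maximize $|\det(b_i)_{i\in I'}|_*\prod_{I'}\lambda_i$ and apply Cramer's rule. ∎

### 2.2. The category

**Definition 2.3.** A *Stokes structure* on a finite-dimensional $F$-vector space $\mathcal L$ consists of the following data.

1. An $R_H$-lattice $\mathcal L_H\subset\mathcal L$ for almost all $H$. We require $\mathcal L_{H+\mathbf 1_j}=\mathcal L_H$ for almost all $H$. We also require that one fixed basis spans $\mathcal L_H$ for almost all $H$ not contained in the zero set of some nonzero element of $R$.
2. Norms $\|\cdot\|_s$ for $s\in\mathbb C^n$. We require a finite definable partition of $\mathbb C^n$ such that each piece carries a basis $(v_j)$ of $\mathcal L$ and definable real functions $a_j$ with
$$\Big\|\sum P_jv_j\Big\|_s=\max_j|P_j|_s\,e^{a_j(s)}.\tag{2.1}$$

A morphism is an $F$-linear map $\varphi$ which respects almost all lattices and satisfies $\|\varphi v\|_s\lesssim\|v\|_s$ for each $v$.

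The associated *Stokes filtration* on a region $W$ is
$$\mathcal L_{\le\mathfrak a}=\{v:\|v\|_s\lesssim|e^{\mathfrak a(s)}|\text{ on }W\}.$$
As in [Sh2], it satisfies $u^m\mathcal L_{\le\mathfrak a}=\mathcal L_{\le\mathfrak a+2\pi i\,m\cdot s}$.

### 2.3. The topological Mellin transform

Let $X$ be a smooth projective compactification of $U$ whose boundary $D$ has simple normal crossings. Let $\widetilde X$ be the real blow-up along $D$. Let $\rho\le1$ be the norm of the canonical section of $\mathcal O(D)$ for a real analytic metric.

Let $\mathcal V$ be a local system on $U$ with a good Stokes structure along $D$, in the sense of [Mo1, Sa]. Cover $\widetilde X$ by finitely many contractible definable charts $O_\alpha$, each relatively compact in a larger chart. On each chart choose a basis $\mathsf e_{\alpha,j}$ splitting the Stokes filtration, with exponents $\mathfrak b_{\alpha,j}$. Each exponent is zero, or is a unit times a monomial with poles along $D$ in ramified local coordinates.

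Let $\mathcal S\subset\mathcal V$ be the constructible sheaf on $\widetilde X$ of sections of rapid decay. It equals $\mathcal V$ on $U$. Near a boundary point, its sections involve only those $\mathsf e_{\alpha,j}$ for which $\operatorname{Re}\mathfrak b_{\alpha,j}\le-c\rho^{-a}$ with $c,a>0$.

We use two known results.

**(G1)** [Ke, Mo1, Sa] Given $(U,E)$, one can choose $X$ so that $E$ extends to a vector bundle $\bar E$ and has good formal structure along $D$. The local system $\mathcal V$ of flat sections of $E^\vee$ then has a good Stokes structure. For a Hermitian metric on $\bar E$, we have on $O_\alpha$
$$C^{-1}\rho^{C_0}\le\frac{|\sum_j z_j\mathsf e_{\alpha,j}|}{\max_j|z_j\exp\mathfrak b_{\alpha,j}|}\le C\rho^{-C_0}\qquad(z\ne0).\tag{2.2}$$
Conversely, every good Stokes structure on $(X,D)$ comes from such an $E$.

**(G2)** [Hi] A rapid decay chain is a chain of $\widetilde X$ modulo $\partial\widetilde X$ with coefficients in $\mathcal S$. The homology of these chains in degree $k$ is $H^{2d-k}(\widetilde X,\mathcal S)$. Integration pairs it perfectly with $H^k_{\rm dR}(U,E)$.

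Two branches of $f^s$ differ by a monomial in $u$. Hence they span a rank one local system $Rf^s$ on $\widetilde X$. Put
$$\mathcal L^{\rm top}=H_d^{\rm rd}(\mathcal S\otimes Ff^s).$$

Fix a large integer $N$. For $x\in U$ and $\mathsf e\in\mathcal V_x$, set
$$\beta_x(\mathsf e)=\rho(x)^{-N}\max\{|\exp\mathfrak b_{\alpha,j}(x)|: x\in O_\alpha,\ \mathsf e\text{ has nonzero coordinate on }\mathsf e_{\alpha,j}\},$$
with $\beta_x(0)=0$. Given $\sigma\in\mathbb R^n$ and an absolute value $|\cdot|_*$, assign to a branch of $f^s$ the weight
$$w(x)=\prod_j|f_j(x)|^{\sigma_j}\,|u_j|_*^{\arg f_j(x)/2\pi}.$$
Multiplying the branch by $u^m$ multiplies $w$ by $|u^m|_*$. For $\sigma=\operatorname{Re}s$ and $|\cdot|_*=|\cdot|_s$, we have $w=|f^s|$.

For $y\in\mathcal V_x\otimes Ff^s$, let $\|y\|_x$ be the infimum of $\max_k|P_k|_*\beta_x(\mathsf e_k)w(x)$ over all expressions $y=\sum P_k\mathsf e_kf^s$. For a chain $\gamma$, let $\|\gamma\|$ be the supremum of the norms of its coefficients along its simplices. Finally, for $v\in\mathcal L^{\rm top}$, put
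$$h(v;\sigma,|\cdot|_*)=\inf\{\|\gamma\|:\gamma\text{ is a rapid decay cycle representing }v\}.$$
This number is finite.

**Definition 2.4.** The *topological Mellin transform* of $(X,D,f,\mathcal V)$ is $\mathcal L^{\rm top}$ with the norms $h(v;\operatorname{Re}s,|\cdot|_s)$, taken up to $\asymp$, and the lattices
$$\mathcal L_H=\{v: h(v;\operatorname{Re}s,|\cdot|_{H,\delta})\text{ is bounded as }\delta\to0\},$$
where $s$ is a general point of $H$.

Theorem 3.5 will show that this is a Stokes structure, independent of the choices once $N$ is large.

## 3. Riemann–Hilbert correspondence

### 3.1. Review of the Mellin transform

The Mellin transform of a holonomic $\mathcal D_{\mathbb T}$-module $M$ is $K\otimes_{\mathbb C[s]}M$, where $s_j=-t_j\partial_j$ and $\psi_j=t_j$. We use two facts from [LS, §§1.1–1.2].

- Every difference module is such a transform.
- (Ore–Sato) Every rank one system has a solution $p(s)\,c^s\prod_k\Gamma(\ell_k(s)+\alpha_k)^{\pm1}$, with $p\in K^\times$, $c\in\mathbb T$, $\alpha_k\in\mathbb C$ and integral linear forms $\ell_k$.

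The next proof uses the standard Noether normalization argument for the Bernstein filtration.

**Proposition 3.1.** *The Mellin transform of any holonomic $\mathcal D_{\mathbb T}$-module $M$ is $\mathcal M(\mathbb T\times\mathbb A^n,\mathrm{pr}_{\mathbb T},E)$ for some flat bundle $E$.*

*Proof.* The module $M$ is holonomic over the Weyl algebra $\mathbb C\langle t,\partial\rangle$. Its characteristic variety for the Bernstein filtration is a cone of dimension at most $n$ in $\mathbb C^{2n}$, with coordinates $(t,\tau)$.

For a symmetric matrix $S$, consider the subspace $\tau+St=0$. Containing a given line of the cone is either impossible or imposes $n$ linear conditions on $S$. These lines form a family of dimension at most $n-1$. So for general $S$, the subspace meets the cone only at $0$. Consequently $M$ is finitely generated over the polynomial ring in the commuting operators $y_j=\partial_j+(St)_j$.

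Regard $E=\mathbb C[x^{\pm1}]\otimes_{\mathbb C}M$ as a finite $\mathbb C[x^{\pm1},y]$-module, and set
$$\nabla_{\partial/\partial y_j}=x_j-t_j,\qquad \nabla_{\partial/\partial x_j}=\partial/\partial x_j+y_j-(Sx)_j .$$
This is a flat connection, so $E$ is locally free. The quotient $E/\sum_j(x_j-t_j)E$ is $M$, and on it $x_j$ and $\nabla_{\partial/\partial x_j}$ act as $t_j$ and $\partial_j$. The top twisted de Rham cohomology is therefore
$$(K\otimes_{\mathbb C}M)\Big/\sum_j(t_j\partial_j+s_j)(K\otimes_{\mathbb C}M),$$
which is the Mellin transform. ∎

### 3.2. The ring $\mathcal Q$

The following ring is a global counterpart of the sheaf $\mathscr Q$ of [Sh2]. Let $\mathcal Q$ consist of the quotients $g(s)/(p(s)P(u))$, where $p\in\mathbb C[s]$ and $P\in R$ are nonzero, and $g$ is entire with
$$\log|g(s)|\le C(1+|\operatorname{Re}s|)\log\langle s\rangle+C|s| .$$
The ring $\mathcal Q$ is stable under shifts. By Stirling's formula and the reflection formula, the Ore–Sato solutions are units of $\mathcal Q$.

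**Lemma 3.2.** *The $\mathbb Z^n$-periodic elements of $\mathcal Q$ are exactly the elements of $F$.*

*Proof.* If $g/(pP)$ is periodic, so is $g/p$. Its polar divisor is both algebraic and periodic, hence empty. By Lemma 2.1, $g/p$ has exponential growth on $\operatorname{Re}s\in[0,1]^n$. It is therefore a Laurent polynomial in $u$. ∎

A *solution* of $\mathcal M$ is a $K$-linear map $v\colon\mathcal M\to\mathcal Q$ with $v(\psi_j\omega)(s)=v(\omega)(s+\mathbf 1_j)$. The solutions form an $F$-vector space $\mathcal L$. Given a basis $\omega_1,\dots,\omega_r$ of $\mathcal M$, we write $v(s)$ for the column $(v(\omega_i)(s))_i$. It satisfies
$$v(s+\mathbf 1_j)=A_j(s)v(s),\qquad A_j\in GL_r(K).$$

Let $\mathcal M=\mathcal M(U,f,E)$, and choose the $\omega_i$ in $\Omega^d(U,E)$.

**Proposition 3.3.** *Integration is an isomorphism $\mathcal L^{\rm top}\to\mathcal L$. The matrix $Y(s)$ formed by a basis of $\mathcal L$ lies in $GL_r(\mathcal Q)$.*

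*Proof.* Consider a cycle with coefficients in $\mathcal S\otimes Rf^s$. Its periods are entire and bounded by
$$Ce^{C|s|}\sup_{0<\rho\le1}\rho^{-C(1+|\operatorname{Re}s|)}\exp(-c\rho^{-a}).$$
They therefore lie in $\mathcal Q$. By Stokes' formula and the definition of $\psi_j$, they give a solution.

The algebraic data are defined over a countable field. If the $s_j$ are algebraically independent over this field, the $\omega_i$ specialize to a basis of $H^d_{\rm dR}(E,\nabla_s)$. Rapid decay homology is computed by a finite complex of free $R$-modules, so it commutes with specialization at general $u$. Applying (G2) at such a point shows that $\dim\mathcal L^{\rm top}=r$ and that the period matrix $Y$ has nonzero determinant.

This determinant solves a rank one system. By Lemma 3.2, it is an element of $F^\times$ times an Ore–Sato solution. Thus $Y\in GL_r(\mathcal Q)$. For any solution $v$, the column $Y^{-1}v$ is periodic, so it lies in $F^r$. ∎

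From now on we identify $\mathcal L^{\rm top}$ with $\mathcal L$.

### 3.3. The technical result

For a finite set $\mathcal P\subset F^\times$ and a nonzero polynomial $q$, call $s$ *regular* if $q(s)\ne0$ and every $P\in\mathcal P$ is defined and nonzero at $u(s)$. For such $s$ and an absolute value $|\cdot|_*$, put
$$\Delta=\max_{P\in\mathcal P}\max\Big\{\frac{|P(u(s))|}{|P|_*},\frac{|P|_*}{|P(u(s))|}\Big\},\qquad\Lambda=C\langle s\rangle^C|q(s)|^{-1}\Delta^C .$$

**Theorem 3.4.** *Let $N$ be sufficiently large. There exist $\mathcal P$, $q$, $C$ and a finite set $\mathfrak B$ of bases of $\mathcal L$ with the following property. For every regular $s$ and every absolute value $|\cdot|_*$, there are a basis $(v_j)\in\mathfrak B$ and numbers $\mu_j>0$ such that*
$$\tfrac12\max_j|P_j|_*\mu_j\le h\Big(\sum P_jv_j;\operatorname{Re}s,|\cdot|_*\Big)\le\max_j|P_j|_*\mu_j\qquad(P_j\in F),\tag{3.1}$$
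$$\Lambda^{-1}\max_j|z_j|\mu_j\le\Big|\sum z_jv_j(s)\Big|\le\Lambda\max_j|z_j|\mu_j\qquad(z_j\in\mathbb C).\tag{3.2}$$
*For $|\cdot|_*=|\cdot|_s$, the basis and the $\mu_j$ can be chosen as restrictions of definable functions on $\mathbb C^n$.*

The proof occupies Section 4.

### 3.4. The Riemann–Hilbert functor

Define
$$\mathcal L_H=\{v\in\mathcal L: v(s)\text{ has no pole along }H\}.$$

**Theorem 3.5.** *Let $\mathcal M=\mathcal M(U,f,E)$.*

1. *There are norms of the form (2.1) such that, on each piece and uniformly in $z\in\mathbb C^r$,*
$$\Big|\sum z_jv_j(s)\Big|\asymp\max_j|z_j|e^{a_j(s)}.\tag{3.3}$$
*For each $v\in\mathcal L$, they satisfy $|v(s)|\asymp\|v\|_s\asymp h(v;\operatorname{Re}s,|\cdot|_s)$.*

2. *For almost all $H$, the module $\mathcal L_H$ is a lattice. A basis of it forms a matrix that is holomorphic and invertible at a general point $s\in H$. For such $s$ and each $v\neq0$, the ratio*
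$$h(v;\operatorname{Re}s,|\cdot|_{H,\delta})\big/\delta^{\operatorname{ord}_Hv}$$
*stays between positive constants as $\delta\to0$. Here $\operatorname{ord}_Hv$ is the order of the column $v(s)$ along $H$.*

*These data form a Stokes structure $\mathrm{RH}(\mathcal M)$, which is the topological Mellin transform.*

*Proof.* (1) Apply Theorem 3.4 to $|\cdot|_s$ and put $a_j=\log\mu_j$. Here $\Lambda\lesssim1$, so (3.2) gives (3.3). The remaining assertions follow from (3.1) and $|P(u(s))|\asymp|P|_s$.

(2) Suppose $H\not\subset\{q=0\}$. Let $P_0\in R$ be the irreducible equation of the divisor under $H$. Choose a smooth point $s\in H$ of $\{P_0(u)=0\}$ with $q(s)\ne0$. Choose it so that, near $s$, each element of $\mathcal P$ and each vector occurring in $\mathfrak B$ is a power of $P_0$ times a nonvanishing holomorphic function or vector.

Take $\nu\in i\mathbb R^n$ transverse to $H$ at $s$. Apply Theorem 3.4 at $s_\delta=s+\delta\nu$ with $|\cdot|_{H,\delta}$. Then $\operatorname{Re}s_\delta=\operatorname{Re}s$, and $\Lambda$ stays bounded as $\delta\to0$.

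Consider a basis $(v_j)$ that is selected for arbitrarily small $\delta$, and put $k_j=\operatorname{ord}_Hv_j$. By (3.2), $\mu_j$ is comparable to $\delta^{k_j}$ for these $\delta$. The matrix with columns $P_0^{-k_j}v_j$ is holomorphic at $s$. Again by (3.2), its inverse is bounded along these $s_\delta$, so it is invertible at $s$. Its columns therefore form a basis of $\mathcal L_H$, and
$$\operatorname{ord}_H\sum P_jv_j=\min_j(\operatorname{ord}_HP_j+k_j).$$
Since $\mathfrak B$ is finite, (3.1) gives the assertion about $h$.

Finally, $\mathcal L_{H+\mathbf 1_j}=\mathcal L_H$ unless $A_j^{\pm1}$ has a pole along $H$. The other condition on the lattices follows from $Y\in GL_r(\mathcal Q)$. ∎

By Proposition 3.1, this defines $\mathrm{RH}(\mathcal M)$ for every difference module. The definition is intrinsic: the lattices are given by poles, and the norms are determined up to $\asymp$ by $|v(s)|$. A rational matrix preserves almost all lattices and has size $\lesssim1$. So $\mathrm{RH}$ is independent of the basis of $\mathcal M$ and is a contravariant functor.

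**Theorem 3.6.** *The functor $\mathrm{RH}\colon\mathsf{Diffc}_n^{\rm op}\to\mathsf{St}_n$ is fully faithful. Its essential image consists of the topological Mellin transforms.*

*Proof.* Faithfulness follows from the invertibility of $Y$.

Let $\varphi\colon\mathrm{RH}(\mathcal M')\to\mathrm{RH}(\mathcal M)$ be a morphism. By Proposition 3.3, there is a unique matrix $\Phi$ over $\mathcal Q$ with $\Phi(s)v(s)=(\varphi v)(s)$ for all $v$. It satisfies
$$\Phi(s+\mathbf 1_j)A_j'(s)=A_j(s)\Phi(s).$$
By Theorem 3.5(2), $\Phi$ has no pole along almost all $H$. Hence $p\Phi$ is entire for some nonzero polynomial $p$.

On a piece of the partition for $\mathcal M'$, with basis $v_j'$ and exponents $a'_j$, we have
$$|\Phi(s)v_j'(s)|\asymp\|\varphi v_j'\|_s\lesssim e^{a_j'(s)}.$$
By (3.3), $|\Phi|\lesssim1$. Lemma 2.1 shows that $\Phi$ is rational. It therefore defines a morphism $\mathcal M\to\mathcal M'$ inducing $\varphi$.

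The description of the image follows from Proposition 3.1, Theorem 3.5 and the converse in (G1). ∎

### 3.5. One variable, and an example

Let $n=1$. Along each coset of $\mathbb Z$, the lattices are constant far to the right and far to the left. They define two free $R$-modules $\mathcal L^\pm\subset\mathcal L$.

A basis of $\mathcal L^\pm$ gives a matrix that is holomorphic and invertible outside a horizontal half-strip directed towards $\mp\infty$. This matrix and its inverse have entries in Shamoto's sheaf $\mathscr Q$ over $S^1\setminus\{\mp1\}$. On that arc, the sheaf attached in [Sh2] to the germ of $\mathcal M^\vee$ is therefore $\mathscr A_{\rm per}\otimes_R\mathcal L^\pm$.

Extend $|\cdot|_s$ to convergent Laurent series in $u^{\pm1}$ by their leading monomials, and extend the norms by (2.1). By (3.3) and Lemma 2.1, a germ $v$ lies in Shamoto's $\mathscr L_{\le\mathfrak a}$ exactly when $\|v\|_s\lesssim|e^{\mathfrak a(s)}|$ on a sector about the given direction. Thus Theorem 3.5 computes the whole wild Stokes structure of a Mellin transform.

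**Example 3.7** (Beta function). Take $U=\mathbb A^1\setminus\{0,1\}$, $f=(x,1-x)$, trivial $E$, and $\omega=dx/(x(1-x))$. The regularized interval $v$ has period $\Gamma(s_1)\Gamma(s_2)/\Gamma(s_1+s_2)$. With principal logarithms,
$$\|v\|_s\asymp\exp\operatorname{Re}\big(s_1\log s_1+s_2\log s_2-(s_1+s_2)\log(s_1+s_2)\big).$$
This is a branch of $|f^s|$ at the saddle $x=s_1/(s_1+s_2)$. For integers $k\gg0$, the lattice along $s_j=-k$ is generated by $(1-u_j)v$, and the lattice along $s_1+s_2=-k$ by $(1-u_1u_2)^{-1}v$. Almost all other lattices are generated by $v$.

## 4. Proof of the technical result

We first show that a class with small periods is represented by a small differential form. We then construct an optimal cycle and a dual cycle, both of complexity bounded independently of $s$. The first bounds the periods from above. The second, paired with the small form, bounds them from below.

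### 4.1. Small differential forms

Fix a Hermitian metric on $X$, and let $\nabla_s^\vee$ be the dual of $\nabla_s$.

**Lemma 4.1.** *For each integer $M\ge0$, there are $C$ and a nonzero polynomial $q$ with the following property. Suppose $q(s)\ne0$. Let $\theta$ be a smooth $\nabla_s^\vee$-closed $d$-form with values in $\bar E^\vee$, vanishing to infinite order along $D$. Then*
$$\inf_\zeta\ \sup_U\rho^{-M}|\theta-\nabla_s^\vee\zeta|\le C\langle s\rangle^C|q(s)|^{-1}\max_i\Big|\int\omega_i\wedge\theta\Big|,$$
*where $\zeta$ runs over smooth forms with compact support in $U$.*

*Proof.* Choose $k\ge1$ bounding the pole order of $\nabla_s$. Let $\mathsf A_m$ and $\check{\mathsf A}_m$ be the total Dolbeault complexes on $X$ of the complexes with terms
$$\Omega_X^p\otimes\bar E\big((m+pk)D\big),\qquad\Omega_X^p\otimes\bar E^\vee\big(-(m+(d-p)k)D\big),$$
and differentials $\nabla_s$ and $\nabla_s^\vee$.

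After tensoring with $\mathbb C[s]$, they are bounded complexes of free modules. Filtering by $p$ shows that their cohomology is finitely generated. Hence it is free and commutes with specialization after some polynomial $q$ is inverted. The same filtration and Serre duality show that integration pairs the two cohomologies perfectly over $K$.

Take $m=M+2$. Choose dual bases in degree $d$, represented by cocycles $\alpha_b$ for $\mathsf A_m$ and $\eta_b$ for $\check{\mathsf A}_m$, with the $\eta_b$ polynomial in $s$.

Since $U$ is affine, $\varinjlim_{m'}\mathsf A_{m'}\otimes K$ computes the algebraic de Rham cohomology. So for some $m'$, each $\alpha_b$ is cohomologous in $\mathsf A_{m'}\otimes K$ to $\sum_ir_{bi}\omega_i$ with $r_{bi}\in K$. Enlarge $q$ to include all denominators. Because $\theta$ is flat along $D$, we obtain
$$\theta=\sum_bc_b\eta_b(s)+\nabla_s^\vee\zeta_0,\qquad c_b=\sum_ir_{bi}(s)\int\omega_i\wedge\theta,\qquad\zeta_0\in\check{\mathsf A}_m .$$
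Here $|\eta_b(s)|\le C\langle s\rangle^C\rho^m$ and $\zeta_0=O(\rho^m)$.

Let $\chi$ be a cutoff equal to $0$ for $\rho\le\epsilon$ and to $1$ for $\rho\ge2\epsilon$, with $|d\chi|\le C/\rho$. Then
$$\theta-\nabla_s^\vee(\chi\zeta_0)=\chi\sum_bc_b\eta_b(s)+(1-\chi)\theta-d\chi\wedge\zeta_0 .$$
After division by $\rho^M$, the last two terms tend uniformly to $0$ with $\epsilon$. The first term satisfies the required bound. ∎

### 4.2. A cell decomposition

Fix cycles $\gamma_1,\dots,\gamma_r$ with coefficients in $\mathcal S\otimes Rf^s$ whose classes form a basis of $\mathcal L$. Let $Y$ be their period matrix. Fix a definable triangulation $\mathcal T$ of $\widetilde X$, compatible with the charts and the boundary, in which these cycles are simplicial. Choose a branch of $\log f$ on each simplex and continue it to the star of that simplex. The arguments of these branches are bounded.

For $\mathsf e$ in any fixed finite set of nonzero flat sections on simplices, (2.2) gives
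$$C^{-1}\rho^{C_0}\le\frac{|\mathsf e|}{\rho^N\beta_x(\mathsf e)}\le C\rho^{-C_0}.\tag{4.1}$$
Take $N$ so large that $\rho^{N-C_0}|\omega_i|$ is bounded for all $i$.

Fix $s$ and $|\cdot|_*$, and put $\sigma=\operatorname{Re}s$. For small $\epsilon>0$, set
$$T=(\log\epsilon)^2,\qquad Z=\{\rho\ge\epsilon\}\times[-T,T'].$$
Here $T'>0$ depends definably on $\epsilon$ and exceeds every value of $\log\beta_x$ on $\{\rho\ge\epsilon\}$. Write $\mathrm{pr}\colon Z\to U$ for the projection. For $(x,t)\in Z$, put
$$\mathcal F_{x,t}=\{\mathsf e:\beta_x(\mathsf e)\le e^t\},\qquad\mathcal G_x=\mathcal F_{x,-T}.$$
These subspaces are intersections of coordinate hyperplanes of the frames, so only finitely many occur. They can only shrink when one passes to nearby points. We have $\mathcal F=\mathcal G$ at the bottom $t=-T$, and $\mathcal F=\mathcal V$ at the top $t=T'$.

The choice of $T$ has two consequences, both as $\epsilon\to0$:

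- $e^{-T}\epsilon^{-C}\to0$ for every $C$;
- the coefficients of any fixed rapid decay chain or form lie in $\mathcal G$ over $\{\rho\le3\epsilon\}$.

For a cell $\mathsf c$ in $Z$, put $\mu(\mathsf c)=\max_{\bar{\mathsf c}}e^tw(x)$. Inequalities involving $\mu$ and $w$ always use the same branch on both sides.

**Lemma 4.2.** *The space $Z$ has a finite regular definable cell decomposition with the following properties.*

1. *Each cell lies over an open simplex of $\mathcal T$, and $\mathcal F,\mathcal G$ are constant on it. The top, the bottom, $\{\rho=\epsilon\}$ and $\{\rho<2\epsilon\}$ are unions of cells.*
2. *There is a definable barycentric subdivision such that $e^tw>\mu(\mathsf c)/2$ on the dual cell $D(\mathsf c)$ of every cell $\mathsf c$.*
3. *The construction depends definably on $(\sigma,\log|u|_*,\epsilon)$. The number of cells is bounded independently of these parameters. So are the masses of the projections to $X$ of the $d$-dimensional cells and dual cells.*

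*Proof.* We use the triangulation theorem for functions [Co, Theorem 4.5]. It states that a continuous definable function on a compact definable set is affine on each simplex of some definable triangulation. The triangulation can be chosen compatible with finitely many given definable subsets.

Treat the simplices $\tau$ of $\mathcal T$ in order of decreasing dimension. Triangulate the part of $Z$ over $\bar\tau$ so that $t+\log w$ is affine on each simplex. Do so compatibly with the faces of $\tau$, the sets needed for (1), and all simplices produced at earlier steps. Keep the open simplices lying over the interior of $\tau$.

A face of a kept simplex is either kept or is subdivided at a later step. We therefore obtain a regular cell complex. Each closed cell is a simplex on which $t+\log w$ is affine, although the affine structures of different cells need not agree.

In each cell $\mathsf c$, choose a point where $e^tw>\mu(\mathsf c)/2$. By induction on dimension, cone the subdivided boundary of $\mathsf c$ from this point, using the affine structure of $\bar{\mathsf c}$. On a cone, an affine function is at least the minimum of its values on the base and at the apex. The dual cell $D(\mathsf c)$ is the union of the simplices belonging to flags $\mathsf c<\mathsf c_1<\cdots$. Since $\mu(\mathsf c_k)\ge\mu(\mathsf c)$, this proves (2).

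The triangulation theorem holds over every o-minimal field. By the compactness theorem, finitely many formulas describe such a construction for all values of the parameters. Definable choice selects one for each value. Finally, rescale $t$ to $[0,1]$. A definable family of $d$-dimensional subsets of $X\times[0,1]$ has bounded $d$-volume, by the Cauchy–Crofton formula [YC, Chapter 5]. This proves (3). ∎

### 4.3. Upper bounds

Consider the finite complex
$$C_k=\bigoplus_{\dim\mathsf c=k}(\mathcal F_{\mathsf c}/\mathcal G_{\mathsf c})\otimes Ff^s .$$
For each of the finitely many possible pairs $\mathcal G_{\mathsf c}\subset\mathcal F_{\mathsf c}$, fix an adapted basis of $\mathcal V$. This gives a basis $b_i=\mathsf c_i\otimes\mathsf e_if^s$ of $C_d$, indexed by $i\in I$. Put $m_i=\mu(\mathsf c_i)$. By construction, $\|\mathrm{pr}_*b_i\|\le m_i$.

For $v=\sum P_k[\gamma_k]$, let $\gamma(v)=\sum P_k\gamma_k$. Let $\gamma^\epsilon(v)$ be its part in $\{\rho>\epsilon\}$. Placed at the top of $Z$, this part defines an element of $C_d$.

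By Lemma 4.2(3), the boundary matrices and the coordinates of these truncated cycles range over a fixed finite set. So does everything obtained from them below by linear algebra. Let $\mathcal P$ contain the $u_j$ and all nonzero elements of $F$ that arise in this way. Then
$$\Delta^{-C}\le|f^s|/w\le\Delta^C$$
on the chosen branches. Assume from now on that $s$ is regular.

Apply Lemma 2.2 to the images of the $b_i$ in $C_d/\partial C_{d+1}$, with weights $1/m_i$. We obtain a basis indexed by $I'\subset I$, whose coordinate forms $\pi_i$ satisfy
$$\pi_i\circ\partial=0,\qquad|\pi_i(b_k)|_*\le m_k/m_i .\tag{4.2}$$
Put $\xi_i(v)=\pi_i(\gamma^\epsilon(v))$. These linear forms lie in a fixed finite set $\Xi\subset\mathcal L^*$. For $\xi\in\Xi$, define
$$\mu_\xi=\limsup_{\epsilon\to0}\ \max\{m_i:i\in I',\ \xi_i=\xi\},$$
where an empty maximum is $0$. We discard $\xi=0$. Inequality (4.7) below shows that the remaining $\mu_\xi$ are finite.

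By the definition of the $\pi_i$, the cycle $\gamma(v)$ is homologous to
$$\sum_{i\in I'}\xi_i(v)\,\mathrm{pr}_*b_i+\mathrm{pr}_*g(v)+\big(\gamma(v)-\gamma^\epsilon(v)\big).$$
Here $g(v)$ is a cellular chain with coefficients in $\mathcal G$. It is linear in $v$, with matrix from a fixed finite set. As $\epsilon\to0$, the norms and the periods of the last two terms tend to $0$. For $g(v)$, this follows from $e^{-T}\epsilon^{-C}\to0$. For the last term, it follows from rapid decay.

Write $h(v)=h(v;\sigma,|\cdot|_*)$. We conclude that
$$h(v)\le\max_\xi|\xi(v)|_*\mu_\xi .\tag{4.3}$$

For $z\in\mathbb C^r$, put $\xi(z)=\sum_kz_k\,\xi([\gamma_k])(u(s))$. By (4.1), the choice of $N$ and the mass bound, the periods of $\mathrm{pr}_*b_i$ are at most $C\Delta^Cm_i$. Specializing the same homology at $s$ gives
$$|Y(s)z|\le C\Delta^C\max_\xi|\xi(z)|\mu_\xi .\tag{4.4}$$

### 4.4. Lower bounds

Fix $i\in I'$. Extend $\pi_i$ to a $d$-cochain $\phi$ on chains with coefficients in $\mathcal V\otimes Ff^s$, by setting it equal to zero on the remaining vectors of the adapted bases. It annihilates $\mathcal G$, and it vanishes on the bottom of $Z$.

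Let $\kappa=\phi\circ\partial$. By (4.2), $\kappa(\mathsf c)$ annihilates $\mathcal F_{\mathsf c}$, and
$$|\kappa(\mathsf c\otimes\mathsf ef^s)|_*\le\mu(\mathsf c)/m_i\qquad(\mathsf e\in\mathcal V).$$
In particular, $\kappa$ vanishes on both the top and the bottom.

The set $Z^\circ=\{\rho>\epsilon\}\times(-T,T')$ is an oriented manifold of dimension $2d+1$. With the usual orientations of dual cells, define the $d$-chain
$$\check\gamma=\mathrm{pr}_*\sum_{\mathsf c\subset Z^\circ,\ \dim\mathsf c=d+1}D(\mathsf c)\otimes\kappa(\mathsf c).$$
Its coefficients lie in the dual local system and annihilate $\mathcal G$. Since $\kappa$ is a cocycle vanishing on the top and the bottom, the boundary of $\check\gamma$ lies in $\{\rho<2\epsilon\}$.

**The size of $\check\gamma$.** Let $(x,t)$ be a point of $D(\mathsf c)$ or sufficiently near it. Then $\mathcal F_{x,t}\subset\mathcal F_{\mathsf c}$ and $e^tw(x)>\mu(\mathsf c)/2$. If $\kappa(\mathsf c)$ does not annihilate $\mathsf e$, it follows that $\beta_x(\mathsf e)>e^t$. Hence
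$$|\kappa(\mathsf c)(y)|_*\le 2\|y\|_x/m_i\qquad(y\in\mathcal V_x\otimes Ff^s).\tag{4.5}$$
The values of $\kappa(\mathsf c)$ on the vectors $\mathsf e_{\alpha,j}f^s$ lie in $\mathcal P\cup\{0\}$. So (2.2), (4.1) and (4.5) show that, after specialization at $s$, the coefficients of $\check\gamma$ have Hermitian norm at most
$$C\Delta^C\rho^{-M}/m_i,\tag{4.6}$$
for an integer $M$ independent of $s$, $|\cdot|_*$ and $\epsilon$. Take $q$ from Lemma 4.1 for this $M$.

**Intersection with $\check\gamma$.** Let $\mathcal G'$ be the sheaf of sections that lie in $\mathcal G$ at every point of their domain. For small $\epsilon$, a fixed rapid decay cycle defines a compactly supported class on $\{\rho>2\epsilon\}$ with coefficients in $\mathcal V/\mathcal G'$. On this open set, $\check\gamma$ is a cycle with coefficients in the annihilator of $\mathcal G'$. Their Poincaré pairing is therefore defined.

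Any two fixed representatives of a rapid decay class, whether chains or smooth forms, give the same pairing for small $\epsilon$. Indeed, a homology between them has coefficients in $\mathcal G'$ over $\{\rho\le3\epsilon\}$.

We compute this pairing in $Z^\circ$, where each dual cell meets its own cell once and meets no other cell of that dimension. This gives
$$\check\gamma\cdot\gamma(v)=\pm\kappa\big(\gamma^\epsilon(v)\times[-T,T']\big)=\pm\phi\big(\gamma^\epsilon(v)\times\{T'\}\big)=\pm\xi_i(v).$$
In the second equality, the bottom contributes nothing, and the side $\{\rho=\epsilon\}$ has coefficients in $\mathcal G$.

Now let $\gamma'$ be any rapid decay cycle representing $v$, and take $\epsilon$ small. Perturb $\check\gamma$ slightly to make it transverse to $\gamma'$. By (4.5) and the ultrametric inequality, $|\xi_i(v)|_*m_i\le2\|\gamma'\|$. Letting $\epsilon\to0$ and then varying $\gamma'$, we obtain
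$$|\xi(v)|_*\mu_\xi\le2h(v).\tag{4.7}$$

Next fix $z\in\mathbb C^r$. Represent the specialization of $\sum z_k\gamma_k$ at $s$ by a closed smooth form $\theta$ with coefficients in $\mathcal S\otimes f^s$. Such a form is obtained from a Čech cocycle and a partition of unity on $\widetilde X$. It vanishes to infinite order along $D$, and its pairings with the $\omega_k$ are the entries of $\pm Y(s)z$.

Let $\zeta$ be a compactly supported smooth form on $U$. For small $\epsilon$, its support avoids the boundary of $\check\gamma$. Hence
$$\xi_i(z)=\pm\int_{\check\gamma}\theta=\pm\int_{\check\gamma}(\theta-\nabla_s^\vee\zeta).$$
By (4.6) and the mass bound,
$$|\xi_i(z)|\,m_i\le C\Delta^C\sup_U\rho^{-M}|\theta-\nabla_s^\vee\zeta| .$$
Let $\epsilon\to0$, take the infimum over $\zeta$, and apply Lemma 4.1. We obtain
$$|\xi(z)|\mu_\xi\le\Lambda\,|Y(s)z| .\tag{4.8}$$

### 4.5. End of the proof of Theorem 3.4

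Since $Y\in GL_r(\mathcal Q)$, we may enlarge $q$ and $\mathcal P$ so that $Y(s)$ is invertible at regular points. By (4.4), the forms $\xi$ with $\mu_\xi>0$ then span $\mathcal L^*$.

Apply Lemma 2.2 to these forms with weights $\mu_\xi$. It gives a basis $\xi^1,\dots,\xi^r$, with weights $\mu_1,\dots,\mu_r$, such that
$$\max_\xi|\xi(v)|_*\mu_\xi=\max_j|\xi^j(v)|_*\mu_j .$$
Add to $\mathcal P$ the finitely many nonzero coefficients and determinants of these changes of basis. The same comparison then holds for the specialized values $\xi(z)$, up to a factor $C\Delta$.

Let $(v_j)$ be the dual basis. It belongs to a fixed finite set $\mathfrak B$. Inequalities (4.3) and (4.7) give (3.1). Inequalities (4.4) and (4.8) give (3.2), after increasing $C$.

For $|\cdot|_*=|\cdot|_s$, the numbers $|P|_s$ are definable functions of $s$. So are the cell weights, the choices made in Lemma 2.2, and the upper limits $\mu_\xi$; these make sense at every $s\in\mathbb C^n$. The definable set where the forms of positive weight fail to span contains no regular point. On that set we choose any fixed basis, with all weights equal to $1$. This proves the last assertion. ∎
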